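\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\LC}{\mathrm{LC}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}

\title{On Characteristically Simple Thompson-like Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented characteristically simple group that is not a direct product of simple groups.
This gives a negative answer to the question, going back to J.~S.~Wilson, of whether every finitely generated characteristically simple group is a direct power of a simple group.
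Finitely generated examples are obtained from two copies of a dendrite rearrangement group whose relative position ranges over a compact group.
The finitely presented example applies the same principle to Thompson's group $V$.
We also show that every countable group embeds in a finitely generated example.
\end{abstract}

\maketitle

\section{Introduction}

A non-trivial group is \textit{characteristically simple} if no proper non-trivial subgroup is invariant under all of its automorphisms.
Minimal normal subgroups and chief factors are of this kind, so these groups are among the basic pieces into which any group decomposes.
A characteristically simple group that has a minimal normal subgroup, and in particular a finite one, is a direct power of a simple group.
For infinite groups this description can fail: the group $\mathbb{Q}$, McLain's groups \cite{McL54} and the groups of locally constant maps from a Cantor space to a non-abelian simple group are all counterexamples.
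None of them is finitely generated, and the following question goes back to Wilson's study \cite{Wil76}.

\medskip
\noindent\textit{Is every finitely generated characteristically simple group a direct power of a simple group?}
\medskip

The closest results known to us point in both directions.
Caprace and Monod \cite{CM11} proved that a compactly generated, topologically characteristically simple, locally compact group is compact, discrete, a real vector group or a quasi-product of topologically simple groups; their theorem says nothing more about the discrete case.
On the other hand, Tyrer Jones \cite{TJ74} showed that a finitely generated group can have infinitely many direct factors.
We are not aware of an earlier answer to the question, for finitely generated or for finitely presented groups.

Thompson-like groups are a natural place to look for examples.
The rearrangement groups of Belk and Forrest \cite{BF19} consist of homeomorphisms that are canonical on the cells of a finite partition.
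Tarocchi \cite{Tar23} built such groups $G_n$ on the Wa\.zewski dendrites $D_n$ and showed that they are finitely generated and dense in $\mathrm{Homeo}(D_n)$; they were later shown to have type $F_\infty$ \cite{PT24}.
His proof that $[G_n,G_n]$ is simple for $n\geq4$ has two steps.
Epstein's double commutator trick \cite{Eps70} finds, inside any non-trivial normal subgroup, a subgroup supported on a small branch, and transitivity then carries it to every other branch.
The methods also apply to some groups that are not simple, such as those of \cite{FWZ26}, but these have a largest proper normal subgroup, which is necessarily characteristic.

Here we let a piecewise-canonical group depend on a parameter that its elements can read but cannot change.
The second step of the argument then splits in two.
Inner automorphisms move a small subgroup around the space, while a dense subgroup of the compact group of parameters moves it, by outer automorphisms, from one parameter to another.
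After the background in Section~\ref{sec:background}, we prove the following.

\begin{maintheorem}
There is a finitely presented characteristically simple group $G$ that has no minimal normal subgroup.
In particular, $G$ is not a direct product of simple groups (Sections~\ref{sec:group} and~\ref{sec:pres}).

For every $n\geq4$, there is a characteristically simple group with no minimal normal subgroup that is generated by two copies of the finitely generated group $[G_n,G_n]$.
Moreover, every countable group embeds in a finitely generated characteristically simple group with no minimal normal subgroup (Section~\ref{sec:density}).
\end{maintheorem}

The finitely generated examples need only a short argument, and most of the paper is about finite presentation.
There the parameter is stored in the center of a finitely presented matrix group, in the spirit of Abels \cite{Abe79}.
We use a presentation that reproduces itself on every cone, as Thompson does in \cite{Tho80}, and we show that the missing relations are central by imitating the classical proof that $K_2$ is central in the Steinberg group \cite{Mil71}.
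The acyclicity theorems of \cite{SW19} and \cite{Li25} then show that no relation is missing.

\section{Background on Boolean Powers and Thompson-like Groups}
\label{sec:background}

This Section fixes the notation and states the results that we quote.
Groups act on the left and $[g,h]=ghg^{-1}h^{-1}$.
A homeomorphism is \textbf{supported} in a set if it fixes every point outside of it.

\subsection{Boolean Powers}

Let $Y$ be a Cantor space and let $S$ be a non-abelian simple group of homeomorphisms of a compact metric space $X$.
For $s\in S$ and a clopen set $U\subseteq Y$, let $s^U$ be the homeomorphism of $Y\times X$ that sends $(y,x)$ to $(y,sx)$ if $y\in U$ and fixes it otherwise.
We write $S^U=\{s^U\mid s\in S\}$ and we identify $S$ with $S^Y$.
The groups $S^U$ generate the \textbf{Boolean power} $\LC(Y,S)$ of locally constant maps $Y\to S$, which is a directed union of finite direct powers of $S$.

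\begin{lemma}
\label{lem:boolean}
Let $L\leq\mathrm{Homeo}(Y\times X)$ be normalized by $S$.
If $s^U\in L$ for some $s\neq1$, then $S^U\leq L$.
If $S\leq L$, then the clopen sets $U$ with $S^U\leq L$ form a Boolean algebra.
\end{lemma}

\begin{proof}
The first claim holds because $S$ is simple.
The second follows from the identities $s^{Y\setminus U}=s(s^U)^{-1}$ and $[s^U,t^{U'}]=[s,t]^{U\cap U'}$, because $S$ is perfect.
\end{proof}

The group $S$ is \textbf{micro-supported} if every non-empty open subset of $X$ supports a non-trivial element of $S$.
In this case, for each $s\neq1$ supported in an open set $O$ there is a $t\in S$ supported in $O$ with $[s,t]\neq1$: take $t\neq1$ supported in an open set that $s$ moves off itself.

\subsection{Dendrite Rearrangement Groups}

A \textbf{branch} of $D_n$ is a component of the complement of a branch point.
We need the following facts from \cite{Tar23} (see its Main Theorem and Sections~3 and~6).
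Every non-empty open subset of $D_n$ contains a branch.
The group $G_n$ is transitive on branches, and it contains an involution that exchanges two branches at the central branch point and fixes the others pointwise; this involution is supported in a branch.
For $n\geq4$, the group $[G_n,G_n]$ is finitely generated and simple.

\subsection{Thompson's Group $V$ and Full Groups}

Let $\C=\{0,1\}^{\mathbb{N}}$, with its uniform probability measure.
The \textbf{cone} $[\alpha]$ is the set of sequences that begin with the finite word $\alpha$.
Thompson's group $V$ consists of the homeomorphisms of $\C$ that have the form $\alpha\omega\mapsto\beta\omega$ on each cone of a finite partition.
It is finitely presented and simple \cite{CFP96}, it is generated by the exchanges of two disjoint cones, and it is acyclic \cite{SW19}.
It is transitive on ordered partitions of $\C$ into a given number of non-empty clopen sets.
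For a non-empty clopen set $A$, the subgroup $V_A$ of elements supported in $A$ is isomorphic to $V$.

The groupoid $\mathcal{O}$ of germs of $V$ has $H_j(\mathcal{O})=0$ for all $j\geq0$ \cite{Mat12}.
By the K\"unneth formula of \cite{Mat16}, the same is true of its product with any Hausdorff ample groupoid.
The \textbf{topological full group} of an ample groupoid is the union of the full groups of its restrictions to compact open sets of units.

\begin{theorem}[Li \cite{Li25}]
\label{thm:li}
Let $\mathcal{G}$ be a Hausdorff ample groupoid and let $\mathcal{R}=\mathbb{N}\times\mathbb{N}$ be the full equivalence relation on $\mathbb{N}$.
If $H_j(\mathcal{G})=0$ for all $j\geq0$, then the topological full group of $\mathcal{R}\times\mathcal{G}$ is acyclic.
\end{theorem}

Indeed, Li constructs a connective spectrum whose homology is that of $\mathcal{G}$, and he identifies the homology of the base component of its infinite loop space with that of the full group of $\mathcal{R}\times\mathcal{G}$.
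The hypotheses of minimality and comparison in \cite{Li25} serve to replace $\mathcal{R}\times\mathcal{G}$ by $\mathcal{G}$, which we do not need to do.

We use acyclicity through the following consequence of the five-term exact sequence.

\begin{lemma}
\label{lem:central}
If $E$ is perfect, $H_2(Q)=0$ and $E\to Q$ is a surjection with central kernel, then $E\to Q$ is an isomorphism.
\end{lemma}

\subsection{Elementary Matrices}

For a ring $R$, let $\EL_d(R)$ be the group generated by the elementary $d\times d$ matrices.
If $R$ is a finitely presented ring and $d\geq4$, then the Steinberg group $\mathrm{St}_d(R)$ is finitely presented \cite{KM99}.
If $R$ has stable rank $s$ and $d\geq s+2$, then the kernel of $\mathrm{St}_d(R)\to\EL_d(R)$ is isomorphic to $K_2(R)$ \cite{vdK76,ST76}.
Together, these results give the following.

\begin{theorem}
\label{thm:EL}
If $R$ is a finitely presented ring of stable rank $2$ with $K_2(R)=0$, then $\EL_6(R)$ is finitely presented.
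\end{theorem}

\section{Characteristic Simplicity from Density}
\label{sec:density}

In this Section we give a criterion for characteristic simplicity and we apply it to dendrite rearrangement groups.

\subsection{A Criterion}

\begin{proposition}
\label{prop:criterion}
Let $S\leq\mathrm{Homeo}(X)$ be simple and micro-supported, and let $\LC(Y,S)\leq L\leq\mathrm{Homeo}(Y\times X)$.
Assume the following.
\begin{enumerate}
\item There is a group $T\leq\mathrm{Homeo}(Y)$, all of whose orbits are dense, such that $\tau\times\mathrm{id}$ normalizes $L$ for each $\tau\in T$.
\item No proper characteristic subgroup of $L$ contains $\LC(Y,S)$.
\item There is a continuous map $\kappa$ from $Y$ to a Cantor space, constant on no non-empty open set, such that $(y,x)\mapsto\kappa(y)$ is $L$-invariant.
\end{enumerate}
Then $L$ is characteristically simple and has no minimal normal subgroup.
\end{proposition}

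\begin{proof}
Let $N$ be a normal subgroup of $L$ and let $g\in N\setminus\{1\}$.
Choose a non-empty clopen set $U\subseteq Y$ and a non-empty open set $O\subseteq X$ such that $g$ moves $U\times O$ off itself.
If $a,b\in L$ are supported in $U\times O$, then $[a,b]=[[a,g],b]\in N$.
We apply this to $s^{U'}$ and $t^{U'}$, where $s,t\in S$ are supported in $O$ and do not commute.
By Lemma~\ref{lem:boolean},
\begin{equation}
\label{eq:small}
S^{U'}\leq N\quad\text{for every clopen set }U'\subseteq U.
\end{equation}

Suppose that $N$ is characteristic.
Then \eqref{eq:small} also holds for the clopen subsets of $\tau U$, for each $\tau\in T$.
Finitely many of the sets $\tau U$ cover $Y$, so $\LC(Y,S)\leq N$, and $N=L$ by~(2).

For any $N$ as above, (3) provides a clopen set $Z$ such that $U$ meets both $\kappa^{-1}(Z)$ and its complement.
The elements of $N$ supported in $\kappa^{-1}(Z)\times X$ form a normal subgroup of $L$.
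By \eqref{eq:small} it is neither trivial nor equal to $N$, so $N$ is not minimal.
\end{proof}

\subsection{Two Copies of a Group in Varying Position}

Let $S$ be a simple group of homeomorphisms of a compact metric space $X$ such that every non-empty open set supports an involution of $S$.
Choose pairwise disjoint non-empty open sets $O_0,O_1,\dots$ whose diameters tend to $0$, and an involution $s_i\in S$ supported in each $O_i$.
For $k$ in the compact group $K=\F^{\mathbb{N}}$, let $h_k=\prod_i s_i^{k_i}$.
The partial products converge uniformly in both variables, so
\[ h(k,x)=(k,h_kx) \]
is a homeomorphism of $K\times X$ of order $2$.
Note that $h_k$ belongs to $S$ for all $k$ in the dense subgroup of finitely supported sequences.

\begin{theorem}
\label{thm:fg}
The group $\widehat S=\langle S,hSh\rangle$ is characteristically simple and has no minimal normal subgroup.
\end{theorem}

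\begin{proof}
Choose $t\in S$ supported in $O_i$ with $[s_i,t]\neq1$.
Then $hth\,t^{-1}=[s_i,t]^{U_i}$, where $U_i=\{k\mid k_i=1\}$.
The sets $U_i$ generate the algebra of clopen sets, so $\LC(K,S)\leq\widehat S$ by Lemma~\ref{lem:boolean}.

We check the hypotheses of Proposition~\ref{prop:criterion}.
The translation $\tau_i$ that changes the $i$-th entry of $k$ commutes with $S$ and satisfies $\tau_ih\tau_i=hs_i=s_ih$.
It therefore normalizes both $S$ and $hSh$, and (1) holds for the group generated by the $\tau_i$.
Conjugation by $h$ is an automorphism of $\widehat S$ that exchanges $S$ and $hSh$, which gives (2).
For (3), take $\kappa$ to be the identity.
\end{proof}

\begin{corollary}
For every $n\geq4$, there is a finitely generated characteristically simple group with no minimal normal subgroup that is generated by two copies of $[G_n,G_n]$.
\end{corollary}

\begin{proof}
A non-empty open subset of $D_n$ contains two disjoint branches, and these support two involutions that are conjugate in $G_n$.
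Their product is both an involution and a commutator, so Theorem~\ref{thm:fg} applies to $S=[G_n,G_n]$.
\end{proof}

\begin{corollary}
\label{cor:embedding}
Every countable group embeds in a finitely generated characteristically simple group with no minimal normal subgroup.
\end{corollary}

\begin{proof}
A countable group embeds in an infinite finitely generated group $E$.
The twisted Brin--Thompson group of the action of $E$ on itself is a finitely generated simple group of homeomorphisms of $\C^E$ that contains $E$ \cite{BZ22}.
It contains an exchange of two bricks inside every non-empty open set, so Theorem~\ref{thm:fg} applies.
\end{proof}

\section{A Rearrangement Group with Parameters}
\label{sec:group}

In $\widehat S$, the entries of the parameter are read at infinitely many different places, and we see no reason for the relations between these readings to follow from finitely many.
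In this Section we define a group $G$ in which the parameter is read through a finitely presented group of matrices.

\subsection{The Linear Groups $\Gamma$ and $P$}

Let $\Sigma$ be the compact vector space $\F^{\mathbb{N}}$, with the two shifts
\[ a(x_0,x_1,\dots)=(x_1,x_2,\dots),\qquad b(x_0,x_1,\dots)=(0,x_0,x_1,\dots). \]
They generate the Jacobson algebra $\Lambda=\F\langle a,b\mid ab=1\rangle$, which has basis $\{b^ia^j\mid i,j\geq0\}$ and contains the matrix units $b^i(1-ba)a^j$ \cite{Jac50}.

Let $W=\Sigma^6\times\Sigma$ and let $\Gamma$ be the group of the maps
\[ W\to W,\qquad (x,k)\mapsto(Ax+\lambda k,\,k),\qquad A\in\EL_6(\Lambda),\ \lambda\in\Lambda^6. \]
We call $k$ the \textbf{parameter}.
The group $\Gamma$ acts faithfully on the Cantor space
\[ Y=\{(x,k)\in W\mid k_0=1\}. \]
Let $M$ be the space of continuous linear functionals on $W$, viewed as functions on $Y$.
It is a $\Gamma$-module under $\gamma m=m\circ\gamma^{-1}$, and it contains the constant function $1=k_0$.
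The sets $\{m=1\}$ generate the algebra of clopen subsets of $Y$.
If $1,n_1,\dots,n_r\in M$ are linearly independent, then $(n_1,\dots,n_r)\colon Y\to\F^r$ is onto.

Finally, let $P=(M\oplus M)\rtimes\Gamma$ be the group of the maps
\[ \F^2\times W\to\F^2\times W,\qquad (z,w)\mapsto\big(z+(m(w),m'(w)),\,\gamma w\big). \]

\begin{proposition}
\label{prop:P}
The group $P$ is finitely presented.
In particular, $\Gamma$ is a finitely generated group and $M$ is a finitely generated $\Gamma$-module.
\end{proposition}

\begin{proof}
Let $\Sigma^*$ be the continuous dual of $\Sigma$, and consider the following ring of operators on $\F\times\Sigma\times\Sigma$:
\[ R=\begin{pmatrix}\F&\Sigma^*&\Sigma^*\\0&\Lambda&\Lambda\\0&0&\F\end{pmatrix}. \]
Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the diagonal idempotents.
Place $a$ and $b$ in position $(2,2)$, let $p$ be the functional $x\mapsto x_0$ in position $(1,2)$, and let $q$ be the identity in position $(2,3)$.
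Consider the relations saying that $2=0$, that the $\varepsilon_i$ are orthogonal idempotents with sum $1$, that $a,b,p,q$ lie in the stated positions, and that $ab=\varepsilon_2$ and $pb=0$.
The ring that they present is spanned by
\[ \varepsilon_1,\quad\varepsilon_3,\quad \varepsilon_2b^ia^j,\quad pa^j,\quad b^ia^jq,\quad pa^jq\qquad(i,j\geq0), \]
and these elements form a basis of $R$.
So $R$ is finitely presented.

The algebra $\Lambda$ is the Leavitt path algebra of the graph made of a loop and an edge from its vertex to a sink.
Its stable rank is $2$ by \cite{AP08}, and \cite{ABC09} gives an exact sequence $K_2(\F)^2\to K_2(\Lambda)\to K_1(\F)$, so $K_2(\Lambda)=0$.
The quotient of $R$ by its nilpotent ideal of strictly triangular matrices is $\F\times\Lambda\times\F$, so $R$ also has stable rank $2$ \cite{Vas71}.
The group $K_2$ of a triangular matrix ring is the sum of those of its diagonal rings \cite{DG76}, so $K_2(R)=0$.
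By Theorem~\ref{thm:EL}, the group $\EL_6(R)$ is finitely presented.

This group acts on $\F^6\times\Sigma^6\times\Sigma^6$ by block triangular matrices whose diagonal blocks range over $\EL_6(\F)$, $\EL_6(\Lambda)$ and $\EL_6(\F)$.
The blocks above the diagonal are arbitrary, because for $r\in\varepsilon_sR\varepsilon_t$ with $s<t$ and for $i\neq j$ we have
\[ 1+rE_{ii}=[1+rE_{ij},\,1+\varepsilon_tE_{ji}]. \]
The subgroup $Q$ in which the first and last diagonal blocks are trivial has finite index, so it is finitely presented.
Keeping only two coordinates of $\F^6$ and only one coordinate of the last factor $\Sigma^6$ defines a morphism $Q\to P$, and padding the off-diagonal blocks with zeros defines a section.
Thus $P$ is a retract of a finitely presented group, so it is finitely presented.
\end{proof}

\subsection{Elements with Trivial Germs}

Some elements of $\Gamma$ fix an open subset of $Y$ pointwise.
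The next Lemma says that a single one accounts for all of them.

\begin{lemma}
\label{lem:germs}
There are an element $\rho\in\Gamma$ and a clopen set $U_*\subseteq Y$, fixed pointwise by $\rho$, with the following property.
If $\gamma\in\Gamma$ is the identity near a point $y\in Y$, then $\gamma$ is a product of conjugates $\delta\rho\delta^{-1}$ with $\delta\in\Gamma$ and $y\in\delta U_*$.
\end{lemma}

\begin{proof}
Let $W_N\leq W$ consist of the vectors whose seven sequences vanish from place $N$ on.
It has the complement $b^NW$, where $b$ acts on each sequence, and we extend automorphisms and functionals of $W_N$ by the identity and by zero on this complement.
Let $X_N=W_N\cap(\Sigma^6\times0)$.
Since $\Lambda$ contains the matrix units, $\Gamma$ contains the group $\Gamma_N$ of all automorphisms of $W_N$ that preserve $X_N$ and act trivially on $W_N/X_N$.

For $d\in X_N$ and a functional $m$ on $W_N$ with $m(d)=0$, let $\theta_{m,d}(w)=w+m(w)d$.
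Call this transvection \textit{good} if $d\neq0$ and $m|_{X_N}\neq0$.
Any two good transvections are conjugate in $\Gamma_N$ for large $N$.
Indeed, $\GL(X_N)$ is transitive on the possible pairs $(m|_{X_N},d)$, and conjugating by a shear $(x,k)\mapsto(x+\lambda k,k)$ fixes $d$ and adds to $m$ any prescribed functional of $k$.
Let $\rho=\theta_{m_*,d_*}$ be good and let $U_*=\{m_*=0\}$.
It remains to write $\gamma$ as a product of good transvections $\theta_{m,d}$ with $m(y)=0$.

As $\gamma$ is the identity near $y$, the map $\gamma-1$ vanishes on $b^NW$ for some $N$.
Each of its entries $\lambda$ then satisfies $\lambda=\lambda(1-b^Na^N)$, so it is a finite sum of matrix units.
After increasing $N$, we have $\gamma\in\Gamma_N$, and $\gamma$ fixes the projection $\bar y$ of $y$ to $W_N$.
Since $k_0=1$ on $Y$, we can choose a complement $X'$ of $X_N$ in $W_N$ that contains $\bar y$.
Then $\gamma$ is the product of an element of $\GL(X_N)$, acting trivially on $X'$, and of transvections $\theta_{m,d}$ with $d\neq0$, $m|_{X_N}=0$ and $m(\bar y)=0$.
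The first factor is a product of good transvections whose functionals vanish on $X'$.
For the others, write $\theta_{m,d}=\theta_{m+m',d}\,\theta_{m',d}$, where $m'$ is a non-zero functional that vanishes on $d$ and on $X'$.
\end{proof}

\subsection{The Group $G$}

\begin{definition}
A \textbf{cell} of $Y\times\C$ is a set $U\times[\alpha]$, where $U$ is non-empty and clopen.
A \textbf{canonical homeomorphism} between cells is a map $(y,\alpha\omega)\mapsto(\gamma y,\beta\omega)$ with $\gamma\in\Gamma$.
We denote by $G$ the group of \textbf{rearrangements}, which are the homeomorphisms of $Y\times\C$ that are canonical on each cell of some finite partition.
\end{definition}

The group $G$ contains $\LC(Y,V)$.
It also contains $P$, acting on $Y$ and on the first two letters of $\C$.
For $g\in G$ and a word $\alpha$, let $g_\alpha$ be the copy of $g$ supported in $Y\times[\alpha]$: if $g(y,\omega)=(y',\omega')$, then $g_\alpha(y,\alpha\omega)=(y',\alpha\omega')$.

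For a clopen set $A\subseteq\C$, let $G_A$ be the subgroup of elements supported in $Y\times A$.
Let $G_\infty$ be the union of the groups $G_A$ for which $A$ does not contain the point $\bar1=111\dots$

\begin{lemma}
\label{lem:acyclic}
The group $G_\infty$ is acyclic.
\end{lemma}

\begin{proof}
The fixed set in $Y$ of an element of $\Gamma$ is empty or a closed affine subspace, so it is clopen or nowhere dense.
Hence the groupoid of germs of $\Gamma$ on $Y$ is Hausdorff.
The groupoid $\mathcal{G}$ of germs of canonical homeomorphisms is its product with $\mathcal{O}$, so all homology groups of $\mathcal{G}$ vanish.
The partition of $\C\setminus\{\bar1\}$ into the cones $[1^j0]$ identifies $G_\infty$ with the topological full group of $\mathcal{R}\times\mathcal{G}$, and Theorem~\ref{thm:li} applies.
\end{proof}

\begin{lemma}
\label{lem:extend}
Given $g_1,\dots,g_\ell\in G$, there are a clopen set $A$ of measure less than $1/4$ and a cone $[\alpha]\subsetneq A$ such that each $g_j$ agrees on $Y\times[\alpha]$ with an element of $G_A$.
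\end{lemma}

\begin{proof}
For long $\alpha$, the projection of $g_j(Y\times[\alpha])$ to $\C$ is a union of boundedly many cones, whose lengths differ from that of $\alpha$ by a bounded amount.
So we can choose $\alpha$ such that these cones and $[\alpha]$ lie in a clopen set $A'$ of measure less than $1/8$.
Let $[\beta]$ be a cone of measure less than $1/8$ disjoint from $A'$, and let $A=A'\cup[\beta]$.
Let $s\in V$ exchange $[\alpha]$ and $[\beta]$, and let $s_j$ be the involution that exchanges $Y\times[\beta]$ with $g_j(Y\times[\alpha])$ by means of $g_js$.
Then $s_js\in G_A$ agrees with $g_j$ on $Y\times[\alpha]$.
\end{proof}

\section{A Finite Presentation for $G$}
\label{sec:pres}

In this Section we define a finitely presented group $H$ with a morphism $\pi\colon H\to G$.
We show that $\pi$ is injective on local copies of the Boolean power, then on local copies of $H$, and finally on all of $H$.

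\subsection{The Group $H$}

Let $\dot P=\{\dot p\mid p\in P\}$ be a second copy of $P$, and let
\[ \widetilde H=\langle\, V,\ P,\ \dot P\mid[\dot P,V_{[1]}]=1\,\rangle. \]
This group is finitely presented by Proposition~\ref{prop:P}.
Let $\pi\colon\widetilde H\to G$ be the identity on $V$ and $P$, with $\pi(\dot p)=p_0$.

Let $u\in V$ be given by $0\omega\mapsto00\omega$, $10\omega\mapsto01\omega$ and $11\omega\mapsto1\omega$.
Since $u^{-1}V_{[01]}u=V_{[10]}$, the assignments
\[ \iota(v)=v_0,\qquad\iota(p)=\dot p,\qquad\iota(\dot p)=u\dot pu^{-1} \]
define an endomorphism $\iota$ of $\widetilde H$.
Its image commutes with $V_{[1]}$, because $u^{-1}V_{[1]}u=V_{[11]}$.
Moreover,
\begin{equation}
\label{eq:iota}
\iota^2(h)=u\,\iota(h)\,u^{-1}\quad\text{for all }h\in\widetilde H.
\end{equation}
This is clear on $V$ and $P$, and it holds on $\dot P$ because $u_0u$ and $u^2$ agree on $[0]$.

For a non-empty word $\alpha$, let $h_\alpha=v\iota(h)v^{-1}$, where $v\in V$ is any element with $v(0\omega)=\alpha\omega$.
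This does not depend on $v$.
We have $\pi(h_\alpha)=\pi(h)_\alpha$, and \eqref{eq:iota} gives $(h_\beta)_\alpha=h_{\alpha\beta}$.
We write $D(h)=h_0h_1$.

Let $\sigma\in V$ change the first letter.
For $m\in M$, let $f_m=(m,0)$ and $f'_m=(0,m)$ in $P$, so that $\pi(f_m)=\sigma^{\{m=1\}}$.
We view $\GL_r(\F)$ as a subgroup of $V$ acting on the first $r$ letters.
As $V$ is simple, we can fix $v^{(1)},\dots,v^{(e)}\in V$ with $\sigma_0=\prod_iv^{(i)}\sigma(v^{(i)})^{-1}$.

Let $B$ be the subgroup generated by $V$ and all the $f_m$.
By Lemma~\ref{lem:boolean}, $\pi(B)=\LC(Y,V)$.
Fix a finite set $B_*\subseteq B$ whose image generates $V^{U_*}$, where $\rho$ and $U_*$ are as in Lemma~\ref{lem:germs}.
The following relations hold after applying $\pi$.
\begin{enumerate}
\item[(R1)] $[h_0,h'_1]=1$.
\item[(R2)] $D(\gamma)=\gamma$ and $[\gamma,v]=1$.
\item[(R3)] $D(f_m)=f'_m$, $[f_m,D(v)]=1$ and $f_1=\sigma$, where $1\in M$ is the constant function.
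\item[(R4)] Each element of $\GL_2(\F)$ conjugates $f_m$ and $f'_m$ according to its linear action on $M\oplus M$.
\item[(R5)] $(f_m)_0=\prod_iv^{(i)}f_m(v^{(i)})^{-1}$.
\item[(R6)] $\rho_0$ commutes with every element of $B_*$.
\end{enumerate}
Here $h$ and $h'$ range over a finite generating set of $\widetilde H$, the elements $\gamma$ and $v$ over finite generating sets of $\Gamma$ and $V$, and $m$ over a finite generating set of the $\Gamma$-module $M$.

Let $H$ be the quotient of $\widetilde H$ by these finitely many relations and by their images under $\iota$.
It is finitely presented.
The morphism $\pi$ descends to $H$, and so does $\iota$ by \eqref{eq:iota}.
From now on, all of the notation above refers to $H$.

Relation (R1) holds for all $h,h'\in H$, so $D$ is an endomorphism of $H$.
Hence (R2) holds for all $\gamma$ and $v$, and $\Gamma$ normalizes $B$.
Conjugating by $\Gamma$ and taking products, we find that (R3) and (R4) hold for all $m$ and $v$, and that $(f_m)_0\in B$ for all $m$.
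Therefore $\iota(B)\leq B$ and $D(B)\leq B$, and $H$ is generated by $B$ together with the elements $\gamma_0$ for $\gamma\in\Gamma$.

Both $B$ and $H$ are perfect.
Indeed, $V$ is perfect, $f_m$ is conjugate in $B$ to both $f'_m$ and $f_mf'_m$, and $\gamma_0=\gamma_{00}\gamma_{01}$ is conjugate to both $\gamma_{00}$ and $\gamma_{01}$.

Call a clopen set $A\subseteq\C$ \textbf{proper} if it is neither empty nor $\C$.
For such a set, choose $v\in V$ with $v[0]=A$ and let
\[ H_A=v\,\iota(H)\,v^{-1},\qquad B_A=v\,\iota(B)\,v^{-1}. \]
These groups do not depend on $v$, because $V_{[0]}\times V_{[1]}$ normalizes $\iota(H)$ and $\iota(B)$.
They contain $V_A$, and $\pi(B_A)=\LC(Y,V_A)$.
If $A\subsetneq A'$ are proper, then choosing $v$ with $v[00]=A$ and $v[0]=A'$ shows that $H_A\leq H_{A'}$ and $B_A\leq B_{A'}$.
Together with (R1), this shows that $H_A$ and $H_{A'}$ commute whenever $A$ and $A'$ are disjoint.

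\subsection{The Boolean Power Inside $H$}

The idea here is to copy the finitely many bits of $y$ that a word reads into the first letters of $\C$, where the elements of $V$ can read them instead.

\begin{lemma}
\label{lem:register}
For every $r\geq1$, the map
\[ \Phi\colon M^r\to H,\qquad(m_1,\dots,m_r)\mapsto\prod_{i=1}^rD^{i-1}(f_{m_i}) \]
is a $\GL_r(\F)$-equivariant morphism whose image commutes with $D^r(B)$.
\end{lemma}

\begin{proof}
By (R3) and because $M\oplus M$ is abelian, $f_m$ commutes with $D(B)$.
Since $D(B)\leq B$, the element $D^{i-1}(f_m)$ commutes with $D^j(B)$ for all $j\geq i$.
This proves everything except equivariance.

The group $\GL_r(\F)$ is generated by the elements $D^{i-1}(A)$ with $A\in\GL_2(\F)$ and $i<r$.
By (R4), such an element acts as required on the $i$-th and $(i+1)$-th factors.
It commutes with the earlier factors because it lies in $D^{i-1}(B)$.
It commutes with the later ones because they lie in $D^{i+1}(H)$, and conjugation by $A$ only permutes the commuting factors of $D^2(h)=h_{00}h_{01}h_{10}h_{11}$.
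\end{proof}

\begin{proposition}
\label{prop:B}
For every proper clopen set $A$, the map $\pi\colon B_A\to\LC(Y,V_A)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $w$ be a word in $V$ and the $f_m$ such that $\pi(w)=1$.
Choose linearly independent $1,n_1,\dots,n_r\in M$, with $r\geq1$, whose span contains every $m$ that occurs in $w$.
To each letter $c$ of $w$ we associate an element $\hat c\in V$.
If $c\in V$, let $\hat c=D^r(c)$.
If $c=f_m$ and $m=\epsilon+\sum\epsilon_in_i$, let $\hat c$ add $\epsilon+\sum\epsilon_iz_i$ to the $(r+1)$-th letter of each sequence $z_1z_2\dots$ in $\C$.

Let $\hat w\in V$ be the corresponding product.
It preserves each cone $[z]$ with $z\in\F^r$, and it acts there as $\pi(w)$ acts on $\{y\}\times\C$, for any $y$ with $(n_1(y),\dots,n_r(y))=z$.
Such a point $y$ always exists, so $\hat w=1$.

Consider the involution $\varphi=\Phi(n_1,\dots,n_r)$, the word $o=0^r$ and the group $N=H_{\C\setminus[o]}$.
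We claim that
\[ \varphi\,\hat c\,\varphi\in c_oN\quad\text{for every letter }c. \]
Note that $D^r(c)\in c_oN$.
If $c\in V$, then $\varphi$ commutes with $\hat c=D^r(c)$, and the claim holds.
If $c=f_m$, then $\hat c=D^r(\sigma)^\epsilon\,\theta$, where $\theta\in\GL_{r+1}(\F)$ adds $\sum\epsilon_iz_i$ to $z_{r+1}$.
Lemma~\ref{lem:register} gives $\theta\varphi\theta^{-1}=\varphi D^r(f_{m+\epsilon})$, so
\[ \varphi\,\hat c\,\varphi=D^r(\sigma)^\epsilon D^r(f_{m+\epsilon})\,\theta=D^r(f_m)\,\theta. \]
As $\theta$ is the identity on $[o]$, it belongs to $N$, and the claim follows.

Since $N$ commutes with $H_{[o]}$, multiplying over the letters gives $1=\varphi\hat w\varphi\in w_oN$.
So $w_o$ lies in $N$, and it commutes with $B_{[o]}$.
Conjugating by $V$, we see that $w_0$ is central in $B_{[0]}$.
Every element of the kernel of $\pi$ on $B_{[0]}$ has this form, so the kernel of $\pi$ on each $B_A$ is central.
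The group $B_A$ is perfect, and $\LC(Y,V_A)$ is acyclic because $V$ is.
We conclude by Lemma~\ref{lem:central}.
\end{proof}

We now identify $B_{[0]}$ with $\LC(Y,V_{[0]})$.

\begin{lemma}
\label{lem:trivial}
If $\gamma\in\Gamma$ is the identity on a clopen set $U$, then $\gamma_{00}$ commutes with $V_{[0]}^U$ in $H$.
\end{lemma}

\begin{proof}
Applying $\iota$ to (R6) shows that $\rho_{00}$ commutes with $V_{[0]}^{U_*}$.
It also commutes with $B_{[01]}$, which contains $V_{[01]}^{U'}$ for every clopen set $U'$.
If $U'\subseteq U_*$, then the conjugates of $V_{[01]}^{U'}$ by $V_{[0]}^{U_*}$ generate $V_{[0]}^{U'}$, because $V_{[0]}$ is simple.
So $\rho_{00}$ commutes with $V_{[0]}^{U'}$.

For $\delta\in\Gamma$, the element $\delta_0=\delta_{00}\delta_{01}$ normalizes $B_{[0]}$.
Conjugating by it, we find that $(\delta\rho\delta^{-1})_{00}$ commutes with $V_{[0]}^{U'}$ for all clopen $U'\subseteq\delta U_*$.
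By Lemma~\ref{lem:germs}, each point of $U$ then has a neighborhood such that $\gamma_{00}$ commutes with $V_{[0]}^{U'}$ for all of its clopen subsets $U'$.
By compactness, $U$ is a finite disjoint union of such sets $U'$.
\end{proof}

\subsection{Injectivity on Local Subgroups}

\begin{lemma}
\label{lem:Hcentral}
For every proper clopen set $A$, the kernel of $\pi$ on $H_A$ is central in $H_A$.
\end{lemma}

\begin{proof}
It suffices to show that $w_{00}=w_{01}$ whenever $\pi(w)=1$, since then $w_{00}$ commutes with $H_{[00]}$.
Equivalently, we show that $w_{00}$ commutes with $\sigma_0$.

For words $\mu,\nu$ and a clopen set $U$, let $t(\mu,\nu,U)\in B_{[0]}$ be the element that exchanges the points $(y,00\mu\omega)$ and $(y,01\nu\omega)$ for all $y\in U$.
By Proposition~\ref{prop:B}, it lies in $B_{[00\mu]\cup[01\nu]}$.
For $\gamma\in\Gamma$, let
\[ t_\gamma(\mu,\nu,U)=\gamma_{00}\,t(\mu,\nu,U)\,\gamma_{00}^{-1}. \]
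These elements obey two rules.

(a) \textit{If $c\in B$ and $\pi(c)$ is the map $(y,\mu\omega)\mapsto(y,\mu'\omega)$ on $\gamma U\times[\mu]$, then $c_{00}$ conjugates $t_\gamma(\mu,\nu,U)$ to $t_\gamma(\mu',\nu,U)$.}
Indeed, $c_{00}\gamma_{00}=\gamma_{00}c'_{00}$ with $c'=\gamma^{-1}c\gamma\in B$, and a computation in $\LC(Y,V_{[0]})$ shows that $c'_{00}$ conjugates $t(\mu,\nu,U)$ to $t(\mu',\nu,U)$.

(b) \textit{If $c=\delta_0$ with $\delta\in\Gamma$, then $c_{00}$ conjugates $t_\gamma(\mu,\nu,U)$ to $t_{\delta\gamma}(\mu,\nu,U)$ when $\mu$ begins with $0$, and commutes with it when $\mu$ begins with $1$.}
Indeed, if $\mu$ begins with $i$, then $t_\gamma(\mu,\nu,U)$ lies in $H_{[00i]\cup[01]}$, because $\gamma_{00}=\gamma_{000}\gamma_{001}$.
For $i=1$ it therefore commutes with $c_{00}=\delta_{000}$.
For $i=0$ it commutes with $\delta_{001}$, so conjugation by $\delta_{000}$ has the same effect on it as conjugation by $\delta_{00}$.

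Write $w$ as a product of elements of $B$ and elements $\delta_0$.
By successive refinements, partition $Y\times\C$ into cells $U\times[\nu]$ so small that, as we follow a cell through the factors of $w$, one of the two rules applies at every step.
For each of these cells we obtain
\[ w_{00}\,t(\nu,\nu,U)\,w_{00}^{-1}=t_\gamma(\mu,\nu,U), \]
where $\pi(w)$ is the map $(y,\nu\omega)\mapsto(\gamma y,\mu\omega)$ on the cell.
Since $\pi(w)=1$, we have $\mu=\nu$, and $\gamma$ is the identity on $U$.
By Lemma~\ref{lem:trivial}, the right-hand side equals $t(\nu,\nu,U)$.
The product of the elements $t(\nu,\nu,U)$ over all the cells is $\sigma_0$, so we are done.
\end{proof}

\begin{proposition}
\label{prop:local}
The map $\pi\colon H\to G$ is onto, and it restricts to an isomorphism $H_A\to G_A$ for every proper clopen set $A$.
\end{proposition}

\begin{proof}
Let $H_\infty$ be the union of the groups $H_A$ with $\bar1\notin A$.
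We first show that $\pi(H_\infty)=G_\infty$.
Let $A,A',A''$ be disjoint non-empty clopen sets that avoid $\bar1$.
Let $v$ and $v'$ be involutions of $V$ that exchange $A$ with $A'$ and with $A''$, respectively, and fix everything else.
For $g\in G_A$, the involution $gvg^{-1}$ exchanges $Y\times A$ and $Y\times A'$.
It is therefore a product of canonical exchanges of two cells $\gamma U\times[\alpha]$ and $U\times[\beta]$, with $[\alpha]\subseteq A$ and $[\beta]\subseteq A'$.
Each of these is the conjugate by $\gamma_\alpha$ of an element of $\LC(Y,V_{A\cup A'})$, so $[g,v]\in\pi(H_\infty)$.
For $g,g'\in G_A$ we get
\[ [g,g']=\big[[g,v],[g',v']\big]\in\pi(H_\infty). \]
Since $G_\infty$ is perfect by Lemma~\ref{lem:acyclic}, it follows that $\pi(H_\infty)=G_\infty$.

The group $H_\infty$ is perfect, and the kernel of $H_\infty\to G_\infty$ is central by Lemma~\ref{lem:Hcentral}.
By Lemmas~\ref{lem:acyclic} and~\ref{lem:central}, this kernel is trivial.
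Each $H_A$ is conjugate under $V$ to a subgroup of $H_\infty$, so $\pi$ is injective on it.
Likewise $\pi(H)$ contains $G_A$ for every proper $A$.

By Lemma~\ref{lem:extend}, each element of $G$ is the product of an element of some $G_A$ and an element of some $G_{\C\setminus[\alpha]}$, with both sets proper.
So $\pi$ is onto.
Hence $\pi(\iota(H))=G_{[0]}$, and conjugating by $V$ gives $\pi(H_A)=G_A$.
\end{proof}

\subsection{Conclusion of the Proof}

\begin{theorem}
\label{thm:fp}
The map $\pi\colon H\to G$ is an isomorphism.
In particular, $G$ is finitely presented.
\end{theorem}

\begin{proof}
The group $H$ is generated by the subgroups $H_A$ with $A$ of measure at most $1/2$.
Indeed, $V$ is generated by exchanges of cones of length at least $2$, each $\gamma_0$ lies in $H_{[0]}$, and $f_m$ is conjugate under $V$ to $f'_m=(f_m)_0(f_m)_1$.

Let $w=c^{(\ell)}\cdots c^{(1)}$ lie in the kernel of $\pi$, where $c^{(j)}\in H_{A_j}$ and each $A_j$ has measure at most $1/2$.
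Apply Lemma~\ref{lem:extend} to the elements $\pi(c^{(j)}\cdots c^{(1)})$.
By Proposition~\ref{prop:local}, we obtain $[\alpha]\subsetneq A$ and elements $h^{(j)}\in H_A$ such that $\pi(h^{(j)})$ agrees with $\pi(c^{(j)}\cdots c^{(1)})$ on $Y\times[\alpha]$.
We may take $h^{(0)}=h^{(\ell)}=1$.
Then $w=e^{(\ell)}\cdots e^{(1)}$, where
\[ e^{(j)}=(h^{(j)})^{-1}c^{(j)}h^{(j-1)}\in H_{A\cup A_j}. \]
The set $A\cup A_j$ is proper, as its measure is less than $3/4$.
Since $\pi(e^{(j)})$ is the identity on $Y\times[\alpha]$, it is the image of an element of $H_{(A\cup A_j)\setminus[\alpha]}$.
That element is $e^{(j)}$ itself, because $\pi$ is injective on $H_{A\cup A_j}$.
Hence every $e^{(j)}$, and so $w$, lies in $H_{\C\setminus[\alpha]}$.
The map $\pi$ is injective on this subgroup, so $w=1$.
\end{proof}

The next statement completes the proof of the Main Theorem.

\begin{theorem}
The group $G$ is characteristically simple and has no minimal normal subgroup.
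\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:criterion} with $S=V$ and $X=\C$.

Let $T$ be the group of translations of $Y$ by finitely supported vectors $(d,d')\in\Sigma^6\times\Sigma$ with $d'_0=0$.
All of its orbits are dense.
The translation by $(d,0)$ is the map $(x,k)\mapsto(x+k_0d,k)$, which belongs to $\Gamma$.
The translation by $(0,d')$ is the map $(x,k)\mapsto(x,\eta k)$, where $\eta k=k+k_0d'$.
Here $\eta\in\Lambda$ and $\eta^2=1$, so this translation conjugates the element of $\Gamma$ given by $(A,\lambda)$ to the one given by $(A,\lambda\eta)$.
Thus $T$ normalizes $\Gamma$, and so it normalizes $G$, which is (1).

Since $\pi$ is onto, $G$ is generated by $\LC(Y,V)$ and the elements $\gamma_0$.
Modulo the normal closure of $V$, the elements $\gamma_0$, $\gamma_{00}$ and $\gamma_{01}$ coincide, so the identity $\gamma_0=\gamma_{00}\gamma_{01}$ makes them trivial.
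This proves (2).
Finally, (3) holds for the parameter $\kappa(x,k)=k$.
\end{proof}

\section{Further Remarks and Questions}

We end by pointing out a limit of these constructions and two matters that we have not investigated.

\begin{remark}
Corollary~\ref{cor:embedding} fails for finitely presented groups, because a finitely presented characteristically simple group has solvable word problem.
This is the usual argument for simple groups, with one addition.
The automorphisms of a finitely presented group can be enumerated, by listing pairs of mutually inverse endomorphisms.
A word is non-trivial exactly when all the generators lie in the subgroup generated by its images under automorphisms, so the non-trivial words can be enumerated as well as the trivial ones.
\end{remark}

\begin{question}
Is there a characteristically simple group of type $F_\infty$ that is not a direct power of a simple group?
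\end{question}

Our proof of finite presentation relies on exchanging disjoint cones, so it needs both torsion and a copy of $V$.

\begin{question}
Is there a finitely presented example that is torsion-free, or one that is amenable?
\end{question}

\end{document}
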